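\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}.}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{\bf Absence of Excited Bound States Below and Above the Ionization Threshold in Non-Relativistic QED}
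\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study atoms and molecules with any number of electrons in the standard model of non-relativistic QED, with or without the Zeeman term, without infrared cutoff, and at any value $\alpha>0$ of the fine structure constant. For a nowhere vanishing ultraviolet cutoff we prove that every exponentially localized eigenvector is a ground state of its spin sector. There are thus no excited bound states at any energy, the ionization continuum included. Between the ground state energy and the ionization threshold the spectrum is purely absolutely continuous. No condition of Golden Rule type is imposed.

The proof continues two-photon decay amplitudes analytically to high frequencies, and shows that the Lie algebra generated by the time evolved densities is weakly dense.
\end{abstract}

\section{Introduction}

The Schr\"odinger operator of an atom or molecule has many bound states. Below the ionization threshold there are the Rydberg series. With two or more electrons there may also be multiply excited states inside the ionization continuum, such as the $2p^2\,{}^3P^e$ level of helium. Once the electrons are coupled to light, all these states are expected to decay, except for those that are lowest among the states with given conserved quantum numbers. The known proofs of decay compute a transition rate in low order of perturbation theory and need it to be non-zero. This is a separate hypothesis for each level. It is hard to check for many electrons, and it has no meaning at large coupling. We show here that it can be dropped.

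We consider $N$ electrons and static nuclei, with Hamiltonian
\begin{equation}\label{H}
  H=\sum_{j=1}^N\Big(\Pi_j^2+\tau\,\sigma_j\cdot B(x_j)\Big)+V+H_f,\qquad \Pi_j=-i\nabla_{x_j}+A(x_j).
\end{equation}
Here $A$ is the quantized vector potential multiplied by the charge $\sqrt\alpha$, $B=\nabla\times A$, $H_f$ is the field energy, and $V$ is the Coulomb energy. For $\tau=1$ the kinetic energy is the Pauli operator. For $\tau=0$ we obtain, after rescaling, the Hamiltonian of Fr\"ohlich, Griesemer and Sigal \cite{FGS}. In that case the total spin is conserved, and we fix its value. Let $E=\inf\sigma(H)$, let $\Sigma$ be the ionization threshold, and assume the binding condition $E<\Sigma$.

It is conjectured, for instance in \cite{FGS}, that the spectrum of $H$ above $E$ is purely absolutely continuous. Our main result concerns exponentially localized states. It says that there are no such states in the singular spectral subspace above $E$, \emph{on either side of $\Sigma$}, for all $N$ and all $\alpha>0$. If the ultraviolet cutoff has zeros, the energy must be below $\Sigma+\Lambda$, where $\Lambda$ is the first zero. Below $\Sigma$ localization is automatic, and so the conjecture holds on $(E,\Sigma)$. For electrons in a harmonic trap $\Sigma=\infty$, and it holds on the whole half-line.

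We do not prove the full conjecture when $\Sigma<\infty$. Singular continuous spectrum above $\Sigma$, and eigenvectors with energy $\geq\Sigma$ that decay more slowly than any exponential, are not excluded. For $N$-body Schr\"odinger operators all non-threshold eigenfunctions decay exponentially \cite{FH}, but the analog for $H$ is not known.

The result depends on the $x$-dependence of $A(x)$, and for $N\geq2$ it is false in the dipole approximation. Indeed, in a harmonic trap without nuclei the relative motion then decouples from the field, as in Kohn's theorem \cite{Ko}, and its infinitely many levels are all stable. The proof has four parts.

1. A state in the singular subspace does not radiate. In particular, its amplitude for decay under emission of two photons of frequencies $\omega_1,\omega_2>0$ vanishes.

2. By localization this amplitude is analytic. We keep $\omega_1+\omega_2$ bounded and send $\omega_1$ to $+\infty$. One photon is then absorbed, and the amplitude describes inelastic X-ray scattering. In the limit only a matrix element of the electron density survives. For $\tau=1$ this leading term cancels, and the next term yields the transverse spin density. So the state cannot be de-excited by a weak external potential either.

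3. The response of the state to any number of such potentials is an eigenvector of a triangular extension of $H$, to which Parts 1 and 2 apply again. Above $\Sigma$ the intermediate states are ionized, and the potentials must be given complex frequencies. The jumps across the real axis then show that no \emph{nested commutator} of time evolved densities connects the state to lower states below $\Sigma$.

4. These nested commutators span a weakly dense set of operators. The interaction between the electrons produces $N$-body observables from one-body observables, and the minimal coupling produces the field.

We close the introduction with a survey of earlier work and of the ideas we borrow. Bach, Fr\"ohlich, Sigal and Soffer \cite{BFS,BFSS} proved absolute continuity for small $\alpha$, away from $E$ and from thresholds, under Golden Rule conditions. The neighborhood of $E$ was treated in \cite{FGS}, for small $\alpha$ and a non-degenerate ground state. The closest result on eigenvalues is that of Fr\"ohlich and Pizzo \cite{FP}. They exclude excited eigenvalues below $\Sigma$ for small $\alpha$, outside an interval around $\Sigma$, by using perturbative decay into one or two photons. At arbitrary coupling, Georgescu, G\'erard and M{\o}ller \cite{GGM} proved local finiteness of the point spectrum and absence of singular continuous spectrum for confined, linearly coupled models. In scattering theory the absence of excited eigenvalues is usually assumed; see \cite{FS}.

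Crossing and analyticity of photon amplitudes go back to \cite{GGT}, and the reduction of X-ray scattering to density matrix elements is classical \cite{PT}. The operators $G$ of Section~\ref{sec:comm} are generalized retarded products \cite{St}. Part 4 is in the spirit of the Lie algebra criterion of control theory \cite{HTC}, and it uses the double commutator familiar from \cite{RG}. The division rules of Appendix~\ref{app:div} are a concrete form of Bishop's property $(\beta)$ \cite{Bi}.

\section{Notations and Main Results}\label{sec:main}

Let $\FF$ be the symmetric Fock space over the space $\mathfrak h$ of square integrable vector fields $f(k)\perp k$. We write $\Phi(f)=a(f)+a^*(f)$, and $a(k,\eps)$ is the annihilation operator for momentum $k$ and real unit polarization $\eps\perp k$. With $P^\perp(k)$ the projection onto $k^\perp$,
\[
  e\cdot A(x)=\Phi\big(e^{-ik\cdot x}c(k)P^\perp(k)e\big),\qquad c(k)=\sqrt\alpha\,\kappa(k)|k|^{-1/2},\qquad H_f=\mathrm d\Gamma(|k|).
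\]
The cutoff $\kappa$ is a real radial Schwartz function with $\kappa(0)\neq0$, and
\[
  \Lambda:=\sup\{r:\ \kappa(k)\neq0\text{ for }|k|<r\}\in(0,\infty].
\]
The potential is
\[
  V(x)=-\sum_{j,l}\frac{\alpha Z_l}{|x_j-R_l|}+\sum_{i<j}\frac{\alpha}{|x_i-x_j|}+v_0|x|^2,\qquad x\in\R^{3N},
\]
where $v_0\geq0$. Atoms and molecules have $v_0=0$.

The Hilbert space $\HH$ consists of the functions in $L^2(\R^{3N};\Sp\otimes\FF)$ that are antisymmetric under simultaneous permutations of positions and spins. For $\tau=1$ we take $\Sp=(\C^2)^{\otimes N}$. For $\tau=0$ we take for $\Sp$ the space of highest weight vectors of a given total spin, which is irreducible under permutations. The operator \eqref{H} with $\tau=0$ on the full electron space is a direct sum of copies of these sector operators.

Let $H_0=1-\Delta_x+v_0|x|^2+H_f$. Then $H$ is self-adjoint on $D(H_0)$ and bounded below; see \cite{HH} for $v_0=0$ and \cite{Ma} in general. Its spectrum is $[E,\infty)$, as one sees by adding distant photons. The ionization threshold is
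\[
  \Sigma=\lim_{R\to\infty}\inf\big\{\sprod{\ph}{H\ph}:\ \ph\in D(H),\ \|\ph\|=1,\ \ph=0\text{ for }|x|<R\big\}.
\]
For neutral and positively charged systems the lowest sector satisfies $E<\Sigma$, and $E$ is an eigenvalue \cite{GLL,LL}.

\begin{theorem}\label{thm:main}
Let $N\geq1$, $\alpha>0$, $\tau\in\{0,1\}$, and assume $E<\Sigma$.
\begin{itemize}
\item[(a)] Let $H\psi=\lambda\psi$ with $E<\lambda<\Sigma+\Lambda$. If $e^{\beta|x|}\psi\in\HH$ for some $\beta>0$, then $\psi=0$.
\item[(b)] The spectrum of $H$ in $(E,\Sigma)$ is purely absolutely continuous.
\end{itemize}
\end{theorem}

If $\kappa$ has no zeros, then (a) holds for all $\lambda>E$. For $\tau=0$ on the full electron space, the only possible singular spectrum below the threshold consists of the lowest energies of the spin sectors, as for ortho-helium.

Modes with $\kappa(k)=0$ form a tensor factor on which $H$ acts as a free field energy. Every vector in the singular subspace is in the vacuum of this factor. We therefore delete these modes, so that $\mathfrak h$ consists of functions on $\{\kappa\neq0\}$.

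We put $\HH^m=D(H_0^{m/2})$ and $\HH^m_\beta=e^{-\beta\langle x\rangle}\HH^m$ for $|m|\leq2$ and $\beta\in\R$. For $m<0$ the spaces $\HH^m$ are defined by duality. The components of $\Pi_j$ map $\HH^m_\beta$ to $\HH^{m-1}_\beta$. Let
\[
  \rho(q)=\sum_je^{-iq\cdot x_j},\qquad S(q,f)=\sum_je^{-iq\cdot x_j}f\cdot\sigma_j\qquad(q,f\in\R^3).
\]
Let $\OO$ be the span of the $\rho(q)$ if $\tau=0$, and the span of the $S(q,f)$ with $f\perp q$ if $\tau=1$. We write $O(t)=e^{itH}Oe^{-itH}$. Let $\fl_0$ be the complex Lie algebra generated by all $O(t)$ with $O\in\OO$ and $t\in\R$. Its elements are bounded on $\HH$ and on $\HH^{\pm2}$.

\begin{theorem}\label{thm:comm}
Let $\KK$ be a closed $H$-invariant subspace of the singular subspace of $H$, on which $H$ and $e^{\beta|x|}$ are bounded for some $\beta>0$. Let $\Delta\subset(E,\Sigma)$ be a compact interval with $\sigma(H\!\restriction\!\KK)-\Delta\subset(0,\Lambda)$. Then
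\[
  E_\Delta(H)\,G\,\KK=\{0\}\qquad\text{for all }G\in\fl_0.
\]
\end{theorem}

\begin{theorem}\label{thm:lie}
The closure of $\fl_0$ in the weak operator topology of $B(\HH^2,\HH^{-2})$ contains $B(\HH)$.
\end{theorem}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
In case (a) let $\KK=\C\psi$. In case (b) fix $\lambda\in(E,\Sigma)$, and let $\KK$ be the singular subspace for a small interval around $\lambda$. It is exponentially localized by Lemma~\ref{lm:res}. In both cases the interval $(\max(E,\lambda-\Lambda),\min(\lambda,\Sigma))$ is not empty. Hence Theorem~\ref{thm:comm} applies to an interval $\Delta$ of positive length. Choose $0\neq\xi\in E_\Delta(H)\HH$. Since $\xi\in\HH^2$ and $\KK\subset\HH^2$, the two theorems give $\sprod{\xi}{Gv}=0$ for all $G\in B(\HH)$ and $v\in\KK$. So $\KK=\{0\}$.
\end{proof}

\section{Proof of the Commutator Theorem}\label{sec:comm}

In this section we prove Theorem~\ref{thm:comm}. The resolvent estimates and the high-frequency expansion are deferred to Appendix~\ref{app:op}, and the rules for division to Appendix~\ref{app:div}.

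Let $M=H\!\restriction\!\KK$, and let $T:\KK\to\HH$ be the inclusion. We set
\[
  \BB^m_\beta=B(\KK,\HH^m_\beta),\qquad\BB=\BB^0_0,\qquad LX=HX-XM,\qquad s_*=\sup\sigma(M)-\Sigma.
\]
Thus $LT=0$. We call an operator \emph{localized} if it belongs to $\BB^2_\beta$ for some $\beta>0$. The operator $T=(H+i)^{-1}T(M+i)$ is localized, by Lemma~\ref{lm:res}. After splitting $\KK$ into finitely many spectral subspaces, we may assume that
\[
  \sigma(M)-\Delta\subset I\subset\bar I\subset(\max(0,s_*),\Lambda)
\]
for some bounded open interval $I$.

Let $F(z)$ be holomorphic near a real point. We say that $F$ is \emph{divisible} there if the function $(L+z)^{-1}F(z)$, defined off the real axis, continues holomorphically across it. The continuation is called the quotient. Its basic properties are (D1)--(D4) of Lemma~\ref{lm:div}.

\subsection*{Response systems}

Let $O_0,\dots,O_\ell\in\OO$ and $\nu_1,\dots,\nu_\ell\in\C$. We write $\nu_J=\sum_{j\in J}\nu_j$, and we always assume that the frequencies are \emph{hierarchical}:
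\[
  0<|\Ima\nu_j|<|\Ima\nu_J|\quad\text{for all }j\geq1\text{ and }\emptyset\neq J\subset\{1,\dots,j-1\},\qquad\Ima\nu_1\neq0.
\]
For $z$ near $I$ put $\nu_0=z-\nu_1-\dots-\nu_\ell$. Let $u_0,\dots,u_\ell$ be commuting formal variables with $u_j^2=0$, and define $\partial u^J=\nu_Ju^J$. On polynomials $X=\sum_JX_Ju^J$ with coefficients in $\BB$ we consider
\[
  \LL=L+\partial+\sum_{j=0}^\ell u_jO_j.
\]
The \emph{response system} is $\LL X=0$, $X_\emptyset=T$. Its rows are
\begin{equation}\label{rows}
  (L+\nu_J)X_J=-\sum_{j\in J}O_jX_{J\setminus j}.
\end{equation}
The bottom row, $J=\emptyset$, has frequency $0$. The top row, $J=\{0,\dots,\ell\}$, has frequency $z$. All other rows are called inner. They have non-real frequencies, and by Lemma~\ref{lm:res}(ii) they have unique localized solutions. The system is \emph{solvable} if the right side of the top row is divisible on $I$. In that case $X=X(z)$ is holomorphic and localized near $I$, by (D3). Note that $\LL-H$ is bounded on all our spaces and commutes with $a(k,\eps)$.

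\begin{lemma}\label{lm:G}
Each response system has an associated operator $G\in B(\HH)$, independent of $z$ and holomorphic in $\nu_1,\dots,\nu_\ell$, with the following properties. If $\ell=0$, then $G=O_0$.
\begin{itemize}
\item[(a)] The right side of the top row is divisible at a point of $I$ if and only if $GT$ is.
\item[(b)] Let $G'(s)$ belong to the system obtained by appending $O_{\ell+1}=O$ and $\nu_{\ell+1}=s$. Then $G'(s)-[(\ad_H+s)^{-1}O,G]$ extends to a bounded holomorphic function on a strip around the real axis.
\end{itemize}
\end{lemma}

\begin{proof}
For non-real $\nu$,
\begin{equation}\label{adres}
  (\ad_H+\nu)^{-1}O=-i\int_0^{\pm\infty}e^{it\nu}O(t)\,dt,\qquad\pm\Ima\nu>0.
\end{equation}
Hence there is a unique polynomial $\Omega=1+\sum_{J\neq\emptyset}\Omega_Ju^J$ in $u_1,\dots,u_\ell$ with $(\ad_H+\partial)\Omega=-\sum_{j\geq1}u_jO_j\Omega$. Its coefficients are bounded on $\HH$ and $\HH^{\pm2}$, and it is invertible. Let $G$ be the coefficient of $u_1\cdots u_\ell$ in $\Omega^{-1}O_0\Omega$. The substitution $X=\Omega T+u_0\Omega Y$ turns $\LL X=0$ into
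\[
  (L+\partial+\nu_0)Y=-\Omega^{-1}O_0\Omega T.
\]
This system is diagonal. Its last row is $(L+z)Y_{\{1,\dots,\ell\}}=-GT$, and the other rows have non-real frequencies. This proves (a).

For the longer system we have $\Omega'=\Omega(1+u_{\ell+1}\Theta)$, where $(\ad_H+\partial+s)\Theta=-\Omega^{-1}O\Omega$. So $G'(s)$ is the coefficient of $u_1\cdots u_\ell$ in $[\Omega^{-1}O_0\Omega,\Theta]$. Here $\Theta_\emptyset=-(\ad_H+s)^{-1}O$. For $J\neq\emptyset$ the coefficient $\Theta_J$ involves $(\ad_H+\nu_J+s)^{-1}$, which is bounded and holomorphic in a strip around the real axis. This proves (b).
\end{proof}

\begin{prop}\label{pp:solv}
Every response system is solvable.
\end{prop}

\begin{proof}
We use induction on $\ell$. To start it we allow $\ell=-1$, where $\LL=L$, $X=T$, $z=0$, and the only row is both bottom and top. Let $X$ solve a system with $\ell\geq-1$. Appending $(O,s)$ adds the rows
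\begin{equation}\label{new}
  (\LL+s)W=F
\end{equation}
with $F=-OX$. Their top frequency is $z'=z+s$. Fix $z_0\in I$. We call a source $F$ \emph{admissible} if, after the lower rows of \eqref{new} have been solved, the right side of the top row is divisible by $L+z'$ near $z'=z_0$.

If $\ell=-1$, then $s=z'$, and we put $s_0=z_0$. If $\ell\geq0$, we fix $s_0\in(0,\Lambda)$ so small that $z_0-s_0\in I$. We then treat $s$ as a parameter near $s_0$, and $z=z'-s$. In what follows $n,n_i,\eps,\eps_i$ are real unit vectors with $\eps\perp n$ and $\eps_i\perp n_i$. All bounds and neighborhoods are uniform in these vectors.

\step{1} \emph{One photon.} For $k=\omega n$ with $\omega\in\C$ let
\[
  J(k,\eps)=\sum_je^{-ik\cdot x_j}\big(2\eps\cdot\Pi_j-i\tau\,\sigma_j\cdot(k\times\eps)\big).
\]
For real $k$ the canonical commutation relations give
\begin{align*}
  a(k,\eps)H&=(H+|k|)a(k,\eps)+c(k)J(k,\eps),\\
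  [a(k_2,\eps_2),J(k_1,\eps_1)]&=2c(k_2)\,\eps_1\cdot\eps_2\,\rho(k_1+k_2).
\end{align*}
These identities are understood weakly, against vectors in $\HH^2$ with finitely many photons, which form a core of $H$.

Let $z$ be real. Both $X$ and $HX=(H-\LL)X$ map $\KK$ boundedly into $D(H_f)$. Moreover $\int|k|\,\|a(k)\ph\|^2dk\leq\|H_f^{1/2}\ph\|^2$ and $\iint|k_1||k_2|\,\|a(k_1)a(k_2)\ph\|^2dk_1dk_2\leq\|H_f\ph\|^2$. Therefore
\[
  U=-\frac{a(k,\eps)X}{c(k)},\qquad W=\frac{a(k_1,\eps_1)a(k_2,\eps_2)X}{c(k_1)c(k_2)}
\]
are bounded maps from $\KK$ to square integrable functions of the momenta, on compact subsets of $0<|k|,|k_i|<\Lambda$. Applying the annihilation operators to $\LL X=0$, we get
\begin{align}
  (\LL+\omega)U&=J(k,\eps)X,\label{one}\\
  (\LL+\omega_1+\omega_2)W&=F:=J_2U_1+J_1U_2-2\eps_1\cdot\eps_2\,\rho(k_1+k_2)X,\label{two}
\end{align}
where the index $i$ stands for the arguments $k_i=\omega_in_i$ and $\eps_i$.

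We go through the rows of \eqref{one} from bottom to top. Since $X$ is localized, $J(\omega n,\eps)X$ is holomorphic for $\omega$ near the real axis, with values in some $\BB^0_\beta$, $\beta>0$. The inner rows are solved by the resolvent. The bottom and top rows have real frequencies and square integrable solutions, so their right sides are divisible, by Lemma~\ref{lm:real}. By (D2), (D3) and (D4), $U$ agrees almost everywhere with a function $U(z,\omega)$ that is holomorphic and localized for $z$ near $I$ and $\omega$ near $(0,\Lambda)$. (For $\ell=-1$ there is no variable $z$.) Wherever all frequencies $\nu_J+\omega$ are non-real, $U$ is given by $(\LL+\omega)^{-1}J(\omega n,\eps)X$, and this formula continues it further.

\step{2} \emph{Two photons.} Put $\omega_2=s-\omega_1$. By Step 1, the source $F$ in \eqref{two} is holomorphic with values in $\BB$ for $(s,\omega_1)$ near $(s_0,s_0/2)$. We apply Lemma~\ref{lm:real} to the bottom and top rows of \eqref{two}, with $z$ and $\omega_1$ fixed and real. By (D2) the solution $W$ is jointly holomorphic. Hence $F$ is admissible for $(s,\omega_1)$ in a complex neighborhood of $(s_0,s_0/2)$.

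\step{3} \emph{Continuation to high frequencies.} If $\ell\geq0$, fix $s=s_0+i\gamma$ with a small $\gamma\neq0$ of either sign. Then choose $\eta>0$ much smaller than $|\gamma|$. If $\ell=-1$, only $\eta$ has to be chosen. Let $z'$ vary in the disc of radius $\eta/4$ about $z_0$, and let $\omega_1$ vary in a thin neighborhood of the ray
\[
  \omega_1=r+i\eta,\qquad r\geq s_0/2.
\]
The ray begins in the neighborhood found in Step 2. Along it, all frequencies $\nu_J+\omega_1$ and $\nu_J+\omega_2$ are non-real, and their imaginary parts are bounded away from zero. Therefore $U_1$ and $U_2$ are holomorphic with values in $\BB^2_0$.

More is true for $U_1$: it takes values in $\BB^2_\beta$, with some $\beta>0$ that does not depend on $\gamma$ and $\eta$. For the bottom row this follows from Step 1 if $r\leq z_0$, and from Lemma~\ref{lm:res}(i) if $r\geq z_0$. For the inner rows it follows from Lemma~\ref{lm:res}(ii), and for the top row from Lemma~\ref{lm:res}(i). We choose $\gamma$ and $\eta$ so small that $|\Ima\omega_2|<\beta/2$, and we may assume that $X\in\BB^2_{2\beta}$.

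Then $J_2U_1\in\BB$. The only growing term in $F$ is $J_1U_2$, and it lies in $\BB^0_{-2\eta}$. If $\ell\geq0$, the frequencies of the lower rows of \eqref{two} have imaginary parts of modulus at least $|\gamma|$. Since $\eta\ll|\gamma|$, Lemma~\ref{lm:res}(ii) solves these rows for sources in $\BB^{-2}_{-2\eta}$. The top row has frequency near $z_0>s_*$, where division in $\BB^{-2}_{-2\eta}$ is available. By (D2), $F$ is admissible along the whole ray, for all real unit vectors $n_i\perp\eps_i$.

\step{4} \emph{The limit $r\to\infty$.} Let $e_1,e_2,e_3$ be a positively oriented orthonormal frame, let $t\in\R$, and choose
\[
  n_1=e_1,\qquad n_2=e_1\cos(t/r)-e_2\sin(t/r).
\]
Then $k_1+k_2\to q:=se_1+te_2$. We apply Lemma~\ref{lm:hf} to $J_2U_1$ with weight $\beta$, and to $J_1U_2$ with weight $0$. The following limits hold in $\BB^{-2}_{-2\eta}$, uniformly in $z'$.

If $\tau=0$, take $\eps_1=\eps_2=e_3$. Both $J_2U_1$ and $J_1U_2$ are $O(r^{-2})$, so
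\begin{equation}\label{lim0}
  F\to-2\rho(q)X.
\end{equation}

If $\tau=1$, take $\eps_1=e_2$ and $\eps_2=e_3$. The last term of $F$ then vanishes. We drop the electron index and use components in the frame $e_a$. The spin matrices $h$ of Lemma~\ref{lm:hf} for the two photons are $h_1=-i\sigma_3$ and $h_2=i\sigma_2+O(1/r)$. They anticommute exactly, and $h_2h_1\to i\sigma_1$. Also $\eps_2\cdot k_1=0$, $\eps_1\cdot k_2\to t$, and $\omega_1(\omega_2/\omega_1-\omega_1/\omega_2)\to2s$. Adding the two instances of \eqref{hf}, we find that the coefficient of $e^{-iq\cdot x_j}$ in $\omega_1F$ tends to the limit of
\[
  2s\,h_2h_1+4h_1\Pi_3-4h_2\Pi_2+2t\,h_2+2h_2h_1(1-2\Pi_1).
\]
That is,
\begin{equation}\label{lim1}
  \omega_1F\to2i\sum_je^{-iq\cdot x_j}\,\sigma_j\cdot(e_1+q-2\Pi_j)X.
\end{equation}
By (D1), the limits \eqref{lim0} and \eqref{lim1} are admissible.

\step{5} \emph{Conclusion.} Let $q$ be real with $2s_0<|q|<3s_0$. Put $\hat q=q/|q|$, and let $f\perp q$ be a unit vector. We use the frames
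\[
  e_1=\hat q\cos\theta+f\sin\theta,\qquad e_2=-\hat q\sin\theta+f\cos\theta.
\]
The limits in Step 4 are holomorphic in $(\theta,t)$, with values in $\BB$, as long as $\Ima(se_1+te_2)$ is small. By (D2) they stay admissible when we substitute
\[
  \theta=\pm\arccos(s/|q|),\qquad t=-|q|\sin\theta.
\]
These values are nearly real, and they give $se_1+te_2=q$. For $\tau=0$ it follows that $\rho(q)X$ is admissible. For $\tau=1$ we subtract the two versions of \eqref{lim1}, and we find that $S(q,f)X$ is admissible. The operators $\rho(q)X$ and $S(q,q\times b)X$, $b\in\R^3$, are real analytic in $q$, because $X$ is localized. By (D2) and (D1), $OX$ is admissible for all $O\in\OO$.

This completes the case $\ell=-1$. If $\ell\geq0$, we have shown that $G'(s)T$ is divisible near $z_0$ for $s=s_0+i\gamma$ and all small $\gamma\neq0$. The disc about $z_0$ can be kept fixed while $\gamma$ varies in a compact interval that does not contain $0$. By (D2), divisibility extends to all $s$ for which the longer system is hierarchical. Since $z_0\in I$ was arbitrary, the longer system is solvable.
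\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:comm}]
Let $G$ belong to a response system. The function $z\mapsto E_\Delta(H)(L+z)^{-1}GT$ is holomorphic outside $\sigma(M)-\Delta$ and vanishes at infinity. By Proposition~\ref{pp:solv} and Lemma~\ref{lm:G}(a) it is also holomorphic on $I$. By Liouville's theorem it is zero, and hence $E_\Delta(H)GT=0$. This identity extends to the weakly closed span $\mathfrak Z$ of all such $G$.

Let $g(s)=e^{-\delta s^2-it_0s}$. Integrate $g(s)G'(s)$ along the two lines $\Ima s=\pm\gamma$, with $\gamma$ small, and subtract the results. By Lemma~\ref{lm:G}(b) and \eqref{adres},
\[
  \int_\R\hat g(t)\,[O(t),G]\,dt\in\mathfrak Z,\qquad\hat g(t)=\int_\R e^{its}g(s)\,ds.
\]
Letting $\delta\to0$ gives $[O(t_0),G]\in\mathfrak Z$. So $\mathfrak Z$ contains $\OO$ and is invariant under every $\ad_{O(t)}$. It therefore contains all operators $\ad_{O_\ell(t_\ell)}\cdots\ad_{O_1(t_1)}O_0$. Their time translates span $\fl_0$, and both $\KK$ and $E_\Delta(H)\HH$ are invariant under $e^{itH}$. The theorem follows.
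\end{proof}

\section{The Lie Algebra Generated by the Densities}\label{sec:lie}

This section is devoted to Theorem~\ref{thm:lie}. Let $\fG$ be the closure of $\fl_0$ described there. It is invariant under adjoints and under conjugation with $e^{itH}$. Let $\fl$ be the set of $G\in\fG$ such that $G$ and $G^*$ are bounded on $\HH^2$. We use three rules.
\begin{itemize}
\item[(L1)] $[\fl,\fG]\subset\fG$. In particular, $\fl$ is a Lie algebra.
\item[(L2)] If $G\in\fG$ and $G,G^*\in B(\HH^2,\HH)$, then $[H,G]\in\fG$.
\item[(L3)] If $G$ is as in (L2) and $F\in\fl$ is a smooth function of $x$ with bounded derivatives, then $[[H,F],G]\in\fG$.
\end{itemize}
For (L1), continuity of $\ad_G$ first gives $[\fl_0,\fG]\subset\fG$, and then $[\fl,\fG]\subset\fG$. For (L2), differentiate $G(t)$. Rule (L3) follows from the first two and the Jacobi identity.

For functions $f$ on $\R^3$ we write
\[
  \rho[f]=\sum_jf(x_j),\qquad S_a[f]=\sum_jf(x_j)\sigma_{j,a},\qquad D[f]=[H,\rho[f]]=-i\sum_j\{\Pi_j,\nabla f(x_j)\}.
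\]
For a function $F$ of $x$ we have $[D[f],F]=-2\sum_j\nabla f(x_j)\cdot\nabla_jF$.

\begin{prop}\label{pp:nbody}
For all $f\in C_0^\infty(\R^3)$ we have $\rho[f]\in\fl$, and, if $\tau=1$, $S_a[f]\in\fl$. Moreover there is a ball $Y\subset\R^3$ such that, for all $f_1,\dots,f_N\in C_0^\infty(Y)$ with disjoint supports,
\[
  \rho[f_1]\cdots\rho[f_N]\in\fl,\qquad\text{and, if }\tau=1,\quad S_a[f_1]\rho[f_2]\cdots\rho[f_N]\in\fl.
\]
\end{prop}

\begin{proof}
\step{1} \emph{One-body operators.} For $\tau=0$ the claim follows by Fourier integration. Let $\tau=1$. We have
\[
  [S(q_2,f_2),S(q_1,f_1)]=2iS(q_1+q_2,f_2\times f_1).
\]
If $f_1,f_2$ are orthonormal, every $q$ is a sum $q_1+q_2$ with $q_i\perp f_i$. So $\fl$ contains all $S(q,f)$, and hence all $S_a[f]$. Next,
\[
  [[H,S_3[f]],S_3[g]]=-2\rho[\nabla f\cdot\nabla g]+4\sum_j(fg)(x_j)\big(\sigma_{j,1}B_1(x_j)+\sigma_{j,2}B_2(x_j)\big).
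\]
Replace $f$ by $e^{i\xi\cdot y}f$, take $g=e^{-i\xi\cdot y}$, divide by $|\xi|^2$, and let $|\xi|\to\infty$. This gives $\rho[f]\in\fl$.

\step{2} \emph{The interaction.} If $f$ and $g$ have disjoint supports that avoid the nuclei, then $[D[g],\rho[f]]=[D[g],D[f]]=0$, and
\begin{equation}\label{K}
  [D[g],[H,D[f]]]=\Gamma[g,f]:=-4\alpha\sum_{i\neq j}\nabla g(x_i)\cdot K(x_i-x_j)\nabla f(x_j),
\end{equation}
where
\[
  K(y)=-\nabla\nabla|y|^{-1}+2\int\kappa(k)^2P^\perp(k)\cos(k\cdot y)\,dk.
\]
Indeed, the fields $A$ and $B$ commute with each other at all points. So the kinetic, Zeeman and one-body potential terms of $H$ drop out, by disjointness of the supports. The repulsion gives the first term of $K$, and $[A(x_i),[H_f,A(x_j)]]$ gives the second.

The second term of $K$ is bounded. We can therefore choose a ball $Y$, at positive distance from the nuclei, such that $K(y-y')\neq0$ for all $y\neq y'$ in $Y$.

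\step{3} \emph{Adding a particle.} Assume that all products $F=\rho[f_1]\cdots\rho[f_k]$ with disjoint supports in $Y$ belong to $\fl$. By a partition of unity, it suffices to prove the same for $k+1$ factors supported in arbitrarily small disjoint balls $Y_0,\dots,Y_k\subset Y$. We may thus assume that $e\cdot K(y_0-y_1)e$ has no zero on $\bar Y_0\times\bar Y_1$, for some unit vector $e$. For $\phi\in C_0^\infty(Y_0\times\dots\times Y_k)$ let $\rho[\phi]=\sum\phi(x_{j_0},\dots,x_{j_k})$, the sum running over distinct indices. Let $\mathcal E$ be the space of those $\phi$ with $\rho[\phi]\in\fl$. It is closed under uniform limits within $C_0^\infty$. By (L3) it is invariant under $\nabla h(y_i)\cdot\nabla_{y_i}$ for $h\in C_0^\infty(Y_i)$.

Let $f_i\in C_0^\infty(Y_i)$ and $g\in C_0^\infty(Y_0)$. The operator $[H,[H,F]]$ belongs to $\fG$. It maps $\HH^2$ to $\HH$, and so does its adjoint. The only singular term is $2\sum_j\nabla_jF\cdot\nabla_jV$, and this is $O(1+\sum_{i<j}|x_i-x_j|^{-1})$ because $F$ is smooth and symmetric. By (L3) and \eqref{K},
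\[
  [D[g],[H,[H,F]]]=\sum_{i=1}^k\Gamma[g,f_i]\prod_{l\neq i}\rho[f_l]\in\fl.
\]
Hence $\mathcal E$ contains $\sum_i\nabla g(y_0)\cdot K(y_0-y_i)\nabla f_i(y_i)\prod_{l\neq i}f_l(y_l)$.

Replace $g$ and $f_1$ by $e^{ire\cdot y}g$ and $e^{ire\cdot y}f_1$. In the variables $y_0$ and $y_1$, apply $\nabla h\cdot\nabla$, with $h$ equal to $e^{-ire\cdot y}$ on the respective supports. Divide by $r^6$ and let $r\to\infty$. We obtain
\[
  e\cdot K(y_0-y_1)e\;g(y_0)f_1(y_1)\cdots f_k(y_k)\in\mathcal E.
\]
Sums of such functions approximate every element of $C_0^\infty(Y_0\times\dots\times Y_k)$ uniformly. This completes the induction.

\step{4} \emph{Spin.} Let $\tau=1$ and $F=\rho[f_1]\cdots\rho[f_N]$. Then
\[
  [[H,F],S_a[h]]=-2\sum_j\sigma_{j,a}\nabla h(x_j)\cdot\nabla_jF\in\fl.
\]
Replace $f_1$ by $e^{ire\cdot y}f_1$. Let $h$ equal $e^{-ire\cdot y}$ on the support of $f_1$ and vanish on the other supports. Dividing by $r^2$ and letting $r\to\infty$ gives the last claim.
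\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lie}]
Let $\fg\subset\fG$ be the $\sigma$-weak closure of $\fl$ in $B(\HH)$. It is a Lie algebra, invariant under adjoints and under conjugation with $e^{itH}$. We show that $\fg=B(\HH)$. Let $P$ be the indicator function of $Y^N$, let $\bar P=1-P$, and let $\fg_Y=\{G\in\fg:G=PGP\}$. By Proposition~\ref{pp:nbody}, $\fg_Y$ contains all bounded symmetric functions on $Y^N$, and for $\tau=1$ also the operators $PS_a[f]$.

\step{1} \emph{$\fg$ is irreducible on $\HH$, and $\fg_Y$ is irreducible on $P\HH$.} The functions $\rho[f]$ separate unordered configurations, so they generate all bounded symmetric functions. The first claim therefore follows from Lemma~\ref{lm:irr}.

Since $P\in\fg$, conjugation with $e^{itP}$ preserves $\fg$. By the Trotter formula, so does conjugation with $e^{it(H+\mu\bar P)}$. As $\mu\to\infty$, the forms of $H+\mu\bar P$ increase to the form of the operator $H_Y$ of Lemma~\ref{lm:irr}. By the monotone convergence theorem for forms \cite{Si}, the resolvents converge strongly to $(H_Y-\zeta)^{-1}P$. Hence $e^{it(H+\mu\bar P)}P\to e^{itH_Y}P$ strongly, and $\fg_Y$ is invariant under conjugation with $e^{itH_Y}$. Lemma~\ref{lm:irr} gives the second claim.

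\step{2} \emph{Off-diagonal blocks.} Since $2PG\bar P=(\ad_P^2+\ad_P)G$, the $\sigma$-weakly closed space $\mathcal X=P\fg\bar P$ is contained in $\fg$. For $G\in\fg_Y$ and $X\in\mathcal X$ we have $GX=[G,X]\in\mathcal X$. By Step 1 and the bicommutant theorem, $B(P\HH)\mathcal X\subset\mathcal X$. Let $\mathcal Y\subset\bar P\HH$ be the closed span of the ranges of the operators $X^*$, $X\in\mathcal X$. Then $\mathcal X$ contains $|a\rangle\langle b|$ for all $a\in P\HH$ and $b\in\mathcal Y$.

Let $G\in\fg$. By definition, $\bar PG^*P\HH\subset\mathcal Y$. For $X\in\mathcal X$ we have
\[
  XG\bar P=P[X,G]\bar P+PGPX\in\mathcal X,
\]
and hence $\bar PG^*\mathcal Y\subset\mathcal Y$. So $P\HH\oplus\mathcal Y$ is invariant under $\fg$, and Step 1 gives $\mathcal Y=\bar P\HH$.

Thus $\fg$ contains all finite rank operators between $P\HH$ and $\bar P\HH$. Their commutators generate all finite rank operators of trace zero. These are $\sigma$-weakly dense in $B(\HH)$, because $\dim\HH=\infty$.
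\end{proof}

\appendix
\section{Operator Estimates and Irreducibility}\label{app:op}

The first lemma combines the method of Combes and Thomas \cite{CT} with Rosenblum's formula \cite{Ro}. Its last assertion is due to Griesemer \cite{Gr}.

\begin{lemma}[Weighted resolvents]\label{lm:res}
For non-real $s$, the operator $(L+s)^{-1}$ exists on $\BB$, has norm at most $|\Ima s|^{-1}$, and maps $\BB$ into $\BB^2_0$. Let $s_1>s_*$, $s_2\in\R$ and $\gamma>0$. If $|\beta|$ is small and $m\in\{-2,0\}$, then
\[
  \|(L+s)^{-1}\|_{\BB^m_\beta\to\BB^{m+2}_\beta}\leq C(1+|\Ima s|^{-2})
\]
for all non-real $s$ such that
\[
  \text{(i)}\ \ \Rea s\geq s_1,\qquad\text{or}\qquad\text{(ii)}\ \ \Rea s\geq s_2\text{ and }|\Ima s|\geq\gamma.
\]
The same bounds hold for $(H-\lambda+s)^{-1}:\HH^m_\beta\to\HH^{m+2}_\beta$ with $\lambda\in\sigma(M)$. Finally, $e^{\beta|x|}E_{[E,\lambda_1]}(H)$ is bounded for $\lambda_1<\Sigma$ and small $\beta>0$.
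\end{lemma}

\begin{proof}
The first statement follows by integrating $e^{its}e^{itH}Xe^{-itM}$ over a half-line.

The operator $e^{\beta\langle x\rangle}He^{-\beta\langle x\rangle}-H$ has norm $O(\beta)$ from $\HH^2$ to $\HH$. A Neumann series therefore bounds $R=(H-\zeta)^{-1}:\HH^0_\beta\to\HH^2_\beta$ for small $\beta$, if $\Rea\zeta$ is bounded above and $|\Ima\zeta|\geq\gamma/2$.

Let $\lambda_1<\Sigma$. By the IMS formula there are $\delta>0$ and a radial function $V_1\in C_0^\infty(\R^{3N})$ with $H+V_1\geq\lambda_1+2\delta$. The same Neumann series bounds $R_1=(H+V_1-\zeta)^{-1}$ in the weighted spaces, uniformly for $\Rea\zeta\leq\lambda_1+\delta$. Since $V_1$ has compact support, the identity
\[
  R=R_1+R_1V_1R_1+R_1V_1RV_1R_1
\]
bounds $R$ by $C(1+|\Ima\zeta|^{-1})$ for these $\zeta$. The case $m=-2$ follows by duality. The resolvents in the different weighted spaces are consistent, by analyticity in $\beta$.

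The bounds on $(L+s)^{-1}$ now follow from
\[
  (L+s)^{-1}X=\frac1{2\pi i}\oint(H+s-\zeta)^{-1}X(\zeta-M)^{-1}d\zeta,
\]
where the contour surrounds the convex hull of $\sigma(M)$ at distance $\min(\delta,|\Ima s|/2)$.

If $T$ is the inclusion of a spectral subspace below $\lambda_1$, then $(H+V_1)T-TM=V_1T$. The same contour formula, with $R_1$ in place of the resolvent of $H$, shows that $T$ is localized.
\end{proof}

\begin{lemma}[High frequencies]\label{lm:hf}
Let $r=|\omega|\to\infty$, with $\omega+\omega'$ and $\Ima\omega$ bounded. Let $n\perp\eps$ and $n'\perp\eps'$ be real unit vectors with $n-n'=O(1/r)$. Put $k=\omega n$, $k'=\omega'n'$, and
\[
  h_j=-i\tau\,\sigma_j\cdot(n\times\eps),\qquad h_j'=-i\tau\,\sigma_j\cdot(n'\times\eps'),\qquad d_j=2\eps\cdot\Pi_j-(1-2n\cdot\Pi_j)h_j.
\]
Assume that $(H+\omega)^{-1}$ and $(\LL+\omega)^{-1}$ are uniformly bounded on $\HH^0_\beta$ and $\BB^0_\beta$, respectively. Assume also that $X$ is bounded in $\BB^2_{\beta+|\Ima\omega|}$. Then, in $\BB^{-2}_{\beta-|\Ima\omega'|}$,
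\begin{multline}\label{hf}
  J(k',\eps')(\LL+\omega)^{-1}J(k,\eps)X\\
  =\sum_je^{-i(k+k')\cdot x_j}\Big(\frac{\omega'}{\omega}h_j'h_j+\frac1\omega\big[2\eps'\cdot(\Pi_j-k)h_j-h_j'd_j\big]\Big)X+O(r^{-2}).
\end{multline}
\end{lemma}

\begin{proof}
Write $J=J(k,\eps)=\sum_je^{-ik\cdot x_j}(\omega h_j+2\eps\cdot\Pi_j)$ and $J'=J(k',\eps')$. Individual summands are estimated in the spaces without antisymmetry.

Let $\chi$ be $(1+H_0/r^2)^{-1}$, conjugated with the weight $\beta+|\Ima\omega|$. On $\HH^1$ with this weight, $1-\chi$ has norm $O(1/r)$ into $\HH^0$. Also $\chi$ has norm $O(1)$ into $\HH^1$ and $O(r)$ into $\HH^2$. Put
\[
  w=\sum_je^{-ik\cdot x_j}\big(\omega^{-1}h_j+\omega^{-2}\chi d_j\big).
\]
Since $(H+\omega)e^{-ik\cdot x_j}=e^{-ik\cdot x_j}\big(\omega^2+\omega(1-2n\cdot\Pi_j)+H\big)$, we have
\[
  (H+\omega)w-J=\sum_je^{-ik\cdot x_j}\Big((\chi-1)d_j+\omega^{-1}\big[Hh_j+(1-2n\cdot\Pi_j)\chi d_j\big]+\omega^{-2}H\chi d_j\Big).
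\]
Thus both $w$ and $(H+\omega)w-J$ are $O(1/r)$ as maps $\HH^2_{\beta+|\Ima\omega|}\to\HH^0_\beta$. This remains true if a bounded operator is added to $H$. It has two consequences.

First, $Z:=JX-(\LL+\omega)wX$ is $O(1/r)$ in $\BB^0_\beta$. Second, we can apply the construction to $J'^*=J(-\bar\omega'n',\eps')$, because $\bar\omega+\bar\omega'$ is bounded. This shows that $(H+\bar\omega)^{-1}J'^*$ is $O(1/r)$. By duality, $J'(H+\omega)^{-1}$ is $O(1/r)$ as a map $\HH^0_\beta\to\HH^{-2}_{\beta-|\Ima\omega'|}$. Hence
\[
  J'(\LL+\omega)^{-1}JX-J'wX=J'(H+\omega)^{-1}\big[1-(\LL-H)(\LL+\omega)^{-1}\big]Z=O(r^{-2}).
\]

It remains to expand $J'w$. A term with electron indices $i\neq j$ is $e^{-ik'\cdot x_i-ik\cdot x_j}$ times a sum of operators that are $O(r^{m-2})$ from $\HH^2$ to $\HH^m$, $m=0,1,2$. A plane wave with wave vector of size $r$ has norm $O(r^{-m})$ from $\HH^m$ to $\HH^{-2}$. So these terms are $O(r^{-2})$. The terms with $i=j$ are
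\[
  e^{-i(k+k')\cdot x_j}\big(\omega'h_j'+2\eps'\cdot(\Pi_j-k)\big)\big(\omega^{-1}h_j+\omega^{-2}\chi d_j\big).
\]
Here $k+k'$ and $\eps'\cdot k$ are bounded, and $\omega'/\omega^2=-1/\omega+O(r^{-2})$. Replacing $\chi$ by $1$ costs $O(r^{-2})$. This gives \eqref{hf}.
\end{proof}

\begin{lemma}[Irreducibility]\label{lm:irr}
Let $Y$ be a ball or $\R^3$, and let $P$ be the indicator function of $Y^N$. Let $H_Y$ be the operator in $P\HH$ defined by the form of $H$ on $\HH^1\cap P\HH$. Let $\mathfrak M$ be a von Neumann algebra on $P\HH$ that is invariant under conjugation with $e^{itH_Y}$. Assume that it contains the bounded symmetric functions on $Y^N$, and, if $\tau=1$, the operators $PS_a[f]$. Then $\mathfrak M=B(P\HH)$.
\end{lemma}

\begin{proof}
Since $H_Y$ is bounded below, the Borchers--Arveson theorem \cite[Theorem 3.2.46]{BR} provides a unitary group $V_t\in\mathfrak M$ that induces the same automorphisms of $\mathfrak M$ as $e^{itH_Y}$. The operator $V_t^*e^{itH_Y}$ commutes with $\mathfrak M$ and with $H_Y$. It therefore suffices to show that every orthogonal projection $Q$ commuting with $\mathfrak M$ and $H_Y$ is trivial. For then $e^{itH_Y}\in\mathfrak M$, and $\mathfrak M'$ is trivial.

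Such a $Q$ is a measurable family $Q(x)$ of projections in $\Sp\otimes\FF$, with $Q(\pi x)=\pi Q(x)\pi^{-1}$ for permutations $\pi$. Let $\mathcal U$ be a product of $N$ disjoint balls in $Y$. We identify the vectors supported in the permutations of $\mathcal U$ with $L^2(\mathcal U;\Sp\otimes\FF)$. Let $\mathcal D$ consist of the elements of $\HH^1$ with compact support in $\mathcal U$. Then $Q\mathcal D\subset\mathcal D$. We say that a form $\mathfrak q$ on $\mathcal D$ commutes with $Q$ if $\mathfrak q(Q\ph,\psi)=\mathfrak q(\ph,Q\psi)$.

The form of $H$ commutes with $Q$. Replacing $\ph,\psi$ by $e^{i\xi\cdot x}\ph,e^{i\xi\cdot x}\psi$, with $\xi\in\R^{3N}$, shows that each $\Pi_{j,a}$ commutes with $Q$ on $\mathcal D$. Hence so do the forms $\Pi_j^2$ and $[\Pi_{j,a},\Pi_{j,b}]$, and thus $B(x_j)$. The potential commutes with $Q$, and if $\tau=1$, so does each $\sigma_j$. Subtracting all these terms from $H$, we see that the form of $H_f$ commutes with $Q$. Since $\mathcal D$ is a form core for $H_f$, $Q$ commutes with $e^{itH_f}$.

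Consider the $f$ with $|k|^pf\in\mathfrak h$ for all $p\geq-1/2$ such that $Q$ commutes with $\Phi(e^{-ik\cdot x_1}f)$. They form a real vector space. It contains $ic(k)\,k\times e$ for all $e\in\R^3$, because these functions give $e\cdot B(x_1)$. It is invariant under $e^{it|k|}$. It is also invariant under multiplication by $ik_a$: the commutator of $\Pi_{1,a}$ with such a field is $-i\Phi(-ik_ae^{-ik\cdot x_1}f)$ plus a scalar.

Let $g\in\mathfrak h$ be real-orthogonal to this space. Since $|k|>0$, the identity $\Rea\sprod{g}{e^{it|k|}f}=0$ for all $t$ implies that $g$ is orthogonal to $f$ on almost every sphere. Polynomials are dense in $L^2$ of the sphere. So $k\times g=0$ on $\{\kappa\neq0\}$, and $g=0$. The space is therefore dense. It follows that, for almost every $x\in\mathcal U$, $Q(x)$ commutes with all Weyl operators. Hence $Q(x)=Q_0(x)\otimes1$, with $Q_0(x)$ acting in $\Sp$.

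Now $Q$ commutes with $A(x_j)$, hence with $-i\nabla_{x_j}$, and so $Q_0$ is constant on $\mathcal U$. The set of $N$-tuples of distinct points of $Y$ is connected. Thus $Q_0$ is constant, and it commutes with all permutations. For $\tau=0$ it is trivial by Schur's lemma. For $\tau=1$ it is trivial because it commutes with all $\sigma_j$.
\end{proof}

\section{Division by the Liouvillian}\label{app:div}

We consider functions $F(s)$ that are holomorphic near an open real interval, in one of two settings. In the first, $F$ has values in $\BB$ and the interval is arbitrary. In the second, the interval lies in a half-line $[s_1,\infty)$ with $s_1>s_*$, and $F$ has values in $\BB^m_\beta$, with $m\in\{-2,0\}$ and $|\beta|$ small.

\begin{lemma}\label{lm:div}
The following rules hold.
\begin{itemize}
\item[(D1)] Locally uniform limits of divisible functions are divisible.
\item[(D2)] Let $F(s,p)$ also be holomorphic in a parameter $p$ from a connected open subset of $\C^d$. If $F(\cdot,p)$ is divisible for all $p$ in a set of uniqueness, then it is divisible for all $p$, and the quotient is jointly holomorphic. In particular, one may substitute a holomorphic function $p(s)$ for $p$.
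\item[(D3)] Divisibility does not depend on the space in which $F$ is viewed. If $F$ has values in $\BB^m_\beta$, in one of the two settings, then the quotient has values in $\BB^{m+2}_\beta$.
\item[(D4)] On an arbitrary interval, if $F$ is divisible and has values in $\BB^0_\beta$ with $\beta>0$, then the quotient locally has values in $\BB^2_{\beta'}$ for some $\beta'>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathbb D$ be a small closed disc whose diameter $[a,b]$ lies in the interval. Let $p_0(s)=(s-a)^2(s-b)^2$. On $\partial\mathbb D$ we have $|p_0(s)|\leq C|\Ima s|^2$. By Lemma~\ref{lm:res}, the formula
\begin{equation}\label{cauchy}
  (\mathcal RF)(s)=\frac1{2\pi i\,p_0(s)}\oint_{\partial\mathbb D}\frac{p_0(\zeta)(L+\zeta)^{-1}F(\zeta)}{\zeta-s}\,d\zeta
\end{equation}
defines a holomorphic function inside $\mathbb D$ with values in $\BB^{m+2}_\beta$. It depends linearly and continuously on $F$. By Cauchy's formula, $F$ is divisible on the interval if and only if $(L+s)\mathcal RF=F$ for all such discs. In that case $\mathcal RF$ is the quotient. This proves (D1)--(D3).

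For (D4) let $G$ be the quotient. The function $\log\|1_{|x|>R}G(s)\|$ is subharmonic and bounded above on $\mathbb D$, uniformly in $R$. On two arcs of $\partial\mathbb D$ away from the real axis it is at most $C-cR$, by Lemma~\ref{lm:res}(ii). On a smaller disc it is therefore at most $C-c'R$, with $c'>0$. So $G$ is bounded, hence holomorphic, with values in some $\BB^0_{\beta'}$. The equation $(H+i)G=F+GM-(s-i)G$ then gives values in $\BB^2_{\beta'}$, after decreasing $\beta'$.
\end{proof}

The next lemma is the only place where we use that $M$ has singular spectrum.

\begin{lemma}\label{lm:real}
Let $F$ be holomorphic near the closure of a bounded open interval $I'$, with values in $\BB$. Let $Y:\KK\to L^2(I';\HH)$ be bounded. Suppose that for all $v\in\KK$,
\[
  (H+s)(Yv)(s)-(YMv)(s)=F(s)v
\]
holds weakly for almost every $s\in I'$. Then $F$ is divisible on $I'$, and its quotient $G$ satisfies $G(s)v=(Yv)(s)$ almost everywhere.

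If $F$ depends continuously on further real parameters, and $Y$ is square integrable in $s$ and these parameters, then $F$ is divisible for all values of the parameters, and the last identity holds almost everywhere in all variables.
\end{lemma}

\begin{proof}
The operator $\mathbf H=H+s$ in $L^2(I';\HH)$ has purely absolutely continuous spectrum. For bounded $Z:\KK\to L^2(I';\HH)$ let $\mathbf LZ=\mathbf HZ-ZM$. If $\mathbf LZ=0$, then $Z$ intertwines the spectral measures of $M$ and $\mathbf H$. These are mutually singular, so $Z=0$.

For small real $\delta\neq0$ define $(G_\delta v)(s)=(L+s+i\delta)^{-1}F(s+i\delta)v$. Then
\[
  (\mathbf L+i\delta)(G_\delta-Y)=F(\cdot+i\delta)-F-i\delta Y=O(\delta).
\]
Since $\|(\mathbf L+i\delta)^{-1}\|\leq|\delta|^{-1}$, the operators $G_\delta-Y$ are uniformly bounded, and $\mathbf L(G_\delta-Y)=O(\delta)$. Every weak limit point of $G_\delta-Y$ as $\delta\to0$ is therefore annihilated by $\mathbf L$, and so it vanishes.

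Thus each matrix element of $(L+s)^{-1}F(s)$ has the same weak $L^2$ boundary value on $I'$ from above and from below. By Morera's theorem it continues holomorphically across $I'$. By Cauchy's formula it is the corresponding matrix element of \eqref{cauchy}. This proves the first statement. For the second, integrate against test functions of the parameters and use (D1).
\end{proof}

\end{document}
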